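\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\atanh}{\operatorname{artanh}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Mixing time of the critical Swendsen--Wang dynamics\\ on sparse random graphs}
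\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Swendsen--Wang dynamics for the critical Ising model on sparse random graphs. On a random $d$-regular graph, for every $d\ge3$, we prove that the relaxation time and the worst-case mixing time are both of order $n^{1/4}$ with high probability. This power law was established for the complete graph by Long, Nachmias, Ning and Peres. To our knowledge, the order at criticality had not been determined on any family of sparse random graphs. On the Erd\H{o}s--R\'enyi graph $G(n,d/n)$, with $d>1$, we prove a lower bound of the same order.

We build on recent work of Prodromidis and Sly, who control the partition function at each magnetization through its moments. Path counts under the planted measure give the size of the jumps of the magnetization. A second path count, for the covariance matrix in an arbitrary external field, shows that on regular graphs the magnetization is the only slow variable. As a corollary, we obtain the limit law of the largest critical FK-Ising cluster in both models.
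\end{abstract}

\section{Introduction}

The Swendsen--Wang dynamics \cite{SW} was invented to reduce the slowdown that local Markov chains for the Ising model suffer at the critical temperature. In one step, each edge whose endpoints have equal spins is opened with probability $1-e^{-2\beta}$, and each open cluster then receives a fresh random sign. Guo and Jerrum \cite{GJ} proved that this chain mixes in polynomial time on every graph and at every temperature. A conjecture attributed to Peres (see \cite{FGW}) asserts that $O(n^{1/4})$ steps always suffice on $n$ vertices. Away from criticality, sharp bounds are often available. On graphs of maximum degree $d$, the mixing time is $O(\log n)$ when $(d-1)\tanh\beta<1$ \cite{BCCPSV}, and also in the presence of an external field \cite{CJMYZ}.

At the critical point, the case that is understood is the complete graph. There the magnetization is itself a Markov chain, whose steps are governed by two near-critical Erd\H{o}s--R\'enyi graphs. Long, Nachmias, Ning and Peres \cite{LNNP} used this to show that the mixing time is of order $n^{1/4}$, as had been predicted in the physics literature \cite{RTK}.

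Sparse random graphs are expected to have mean-field critical behavior, so the same power law should hold for them. However, the magnetization is no longer Markovian, and one has to exclude slow modes among exponentially many others. The available upper bounds are that of \cite{GJ} and those obtained by comparison \cite{Ullrich} from polynomial bounds for the Glauber dynamics \cite{BBD1,CCYZ,PS2}. All of them have exponent larger than one. We know of no earlier polynomial lower bound on these graphs.

In this paper we determine the mixing time on the random regular graph $G_{n,d}$ up to a constant factor.

\begin{thm}\label{thm-reg}
Let $d\ge3$ and $\tanh\beta=(d-1)^{-1}$. There are constants $c,C>0$, depending only on $d$, such that with probability $1-o(1)$ the Swendsen--Wang dynamics on $G_{n,d}$ satisfies
\[
cn^{1/4}\le\trel\le Cn^{1/4}\qquad\text{and}\qquad cn^{1/4}\le\tmix\le Cn^{1/4}.
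\]
\end{thm}

In particular, the exponent in the conjecture of Peres cannot be lowered by assuming bounded degrees, even for cubic graphs. For Erd\H{o}s--R\'enyi graphs we prove the lower bound only; the matching upper bound remains open.

\begin{thm}\label{thm-ER}
Let $d>1$ and $\tanh\beta=d^{-1}$. For every $\delta>0$ there is $c>0$ such that, for all large $n$, with probability at least $1-\delta$ the Swendsen--Wang dynamics on $G(n,d/n)$ has $\trel\ge cn^{1/4}$ and $\tmix\ge cn^{1/4}$.
\end{thm}

Our starting point is the work of Prodromidis and Sly \cite{PS} on the magnetization $M=\sum_v\sigma_v$ of these two models. They show that $M$ is of order $n^{3/4}$ by comparing the partition function $Z_m$, restricted to $M=m$, with its mean. On regular graphs, the ratio is explained by short cycles and does not depend on $m$ to leading order. On Erd\H{o}s--R\'enyi graphs, they find that one must also condition on the number of long paths. They are led to this by the heuristic that the correlation of two distant vertices is proportional to the number of long paths that an edge between them would create. We use the comparison.

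The comparison allows us to study one step of the dynamics under the planted measure. Suppose that $M=xn$ with $n^{-1/4}\le x\ll1$. Under the planted measure, the expected number of open paths of length $k$ from a minus vertex decays like $(1-cx)^k$. Summing over $k$, the squared sizes of the minus clusters add up to about $n/x$. One step therefore moves $|M|$ by about $\sqrt{n/x}$, which is $n^{5/8}$ at the typical value of $x$, and
\[
\big(n^{3/4}/n^{5/8}\big)^2=n^{1/4}
\]
steps are needed to cross the range of $|M|$. This is the picture of \cite{LNNP}, and it leads to the lower bounds. In the Erd\"os--R\'enyi case, the return from the planted measure to the original one rests on the path count conditioning of \cite{PS}.

The heuristic says that, at long range, the covariance matrix has rank one. For the upper bound we prove a similar statement on regular expanders which holds in every external field (Lemma \ref{lem-cov}). The covariance is a weighted count of self-avoiding paths. The field changes the weights in a complicated way, but it can only stop a random path early, and summation by parts shows that this creates little correlation in the directions orthogonal to the constants. We deduce that, apart from the entropy carried by $M$, a constant fraction of the relative entropy is lost at each step. What remains is a one-dimensional problem. To solve it from a worst-case start, we extend the moment calculation of \cite{PS} to a local estimate for the law of $M$ that holds far outside the scale $n^{3/4}$.

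Several other tools come from earlier work. The path expansion of the covariance is due to Weitz \cite{Weitz} and Chen, Liu and Vigoda \cite{CLV}. The passage from covariance bounds to entropy inequalities follows Bauerschmidt and Bodineau \cite{BB}, Bauerschmidt and Dagallier \cite{BD}, and Chen and Eldan \cite{CE}. Removing the constant direction on a random regular graph is an idea of Bauerschmidt, Bodineau and Dagallier \cite{BBD2}, who used it for the Kawasaki dynamics under a spectral condition that reaches the critical temperature only for large $d$. The use of isolated vertices to bound the Swendsen--Wang dynamics goes back to \cite{BCSV,BCCPSV}.

Our estimates also describe the critical FK-Ising model, which is the law of the open edges in equilibrium. Let $\mu_\infty$ be the limit law of $n^{-3/4}M$ found in \cite{PS}. Its density is proportional to
\[
\exp\Big(-\tfrac{(d-1)(d-2)}{12d^2}y^4\Big)\qquad\text{or}\qquad
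\exp\Big(\tfrac{X}{\sqrt{2(d-1)}}y^2-\big(\tfrac1{4(d-1)}+\tfrac1{12}\big)y^4\Big),
\]
for $G_{n,d}$ and $G(n,d/n)$ respectively. Here $X\sim N(0,1)$ is the limit of the normalized count of long paths.

\begin{cor}\label{cor-FK}
In both models, let $\cC_1$ be the largest cluster of the critical FK-Ising model. The conditional law of $n^{-3/4}|\cC_1|$ given the graph converges in distribution, for the weak topology, to the image of $\mu_\infty$ under $y\mapsto|y|$. With probability $1-o(1)$, every other cluster has size $o(n^{3/4})$.
\end{cor}

\section{Preliminaries}

Constants $c,C>0$ depend only on $d$ unless a subscript says otherwise, and may change from line to line. We write $A\asymp B$ for $cB\le A\le CB$. The integer $n$ is always large, and values $m$ of the magnetization always have the parity of $n$. We put $\theta=\tanh\beta$ and $p=1-e^{-2\beta}=2\theta/(1+\theta)$.

\subsection{Definitions}

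\begin{defn}
The Ising measure on a graph $G$ is
\[
\mu(\sigma)=\frac1Z\prod_{u\sim v}(1+\theta\sigma_u\sigma_v),\qquad\sigma\in\{-1,1\}^n.
\]
The Edwards--Sokal measure $\bP$ is the law of $(\sigma,\omega)$, where $\sigma\sim\mu$ and $\omega$ contains each edge with equal spins independently with probability $p$. The components of $\omega$ are called clusters. Given $\omega$, their signs $\sigma_\cC$ are independent and uniform. The Swendsen--Wang dynamics is the Markov chain with transition operator $Pf=\bE[\bE(f\mid\omega)\mid\sigma]$.
\end{defn}

The operator $P$ is self-adjoint and nonnegative on $L^2(\mu)$, and
\begin{equation}\label{eq-gap}
\trel=\sup_F\frac{\Var_\mu F}{\bE\Var(F\mid\omega)},\qquad\tmix\ge(\trel-1)\log2.
\end{equation}
Here $\tmix$ is the time needed to come within total variation distance $1/4$ of $\mu$ from the worst start; see \cite[Chapter 12]{LP}. We write $\pi(m)=\mu(M=m)$ and $Y=|M|n^{-3/4}$. The symbols $\PR,\E$ refer to the randomness of the graph.

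\subsection{Entropy}

A \emph{density} is a function $f\ge0$ of $\sigma$ with $\bE f=1$. We always write $\nu=f\bP$. For a random variable $U$, set
\[
\Ent(f\mid U)=\bE\Big[f\log\frac f{\bE(f\mid U)}\Big],\qquad\Ent f=\bE[f\log f],\qquad\D(f)=\Ent(f\mid\omega).
\]
If $U$ is a function of $U'$, then
\begin{equation}\label{eq-chain}
\Ent(f\mid U)=\Ent(f\mid U')+\Ent\big(\bE(f\mid U')\mid U\big)\ge\Ent(f\mid U').
\end{equation}
By Jensen's inequality, $\Ent(Pf)\le\Ent f-\D(f)$. Relative entropy dominates the squared Hellinger distance, so
\begin{equation}\label{eq-hell}
\bE\big(\sqrt f-\sqrt{\bE(f\mid U)}\big)^2\le\Ent(f\mid U).
\end{equation}
The variational formula for entropy, applied to $\frac L2\mathbf 1_A$, gives
\begin{equation}\label{eq-event}
\bP(A\mid U)\le e^{-L}\ \text{a.s.}\quad\Longrightarrow\quad\nu(A)\le\frac2L\big(\Ent(f\mid U)+e^{-L/2}\big).
\end{equation}
Finally, we use Shearer's inequality for product measures \cite{CMT}. If the spins are independent, and $\mathcal I$ is an independent random set containing each vertex with probability at least $\kappa$, then $\kappa\Ent f\le E_{\mathcal I}\Ent(f\mid\sigma_{\mathcal I^c})$.

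\subsection{Partition functions and the planted measure}

In the regular case, the graph is sampled from the configuration model. It is simple with probability bounded away from zero, so statements that hold with high probability pass to $G_{n,d}$.

Let $Z_m=Z\pi(m)$ and $W_m=Z_m/\E Z_m$. The \emph{planted measure} is the law of $(G,\sigma,\omega)$ given by $\PR^*(\cdot)=\E[Z\,\bP(\cdot)]/\E Z$. We quote the following from \cite[Theorems 1.1 and 1.2, Corollary 1.4, Propositions 3.5 and 3.9, Section 4]{PS}.

\begin{thm}[Prodromidis and Sly]\label{thm-PS}
In both models, the conditional law of $n^{-3/4}M$ given $G$ converges in distribution to $\mu_\infty$, and $\log(Z/\E Z)$ is tight. In the regular case, $\log W_{m_0}$ is also tight, where $m_0\in\{0,1\}$ has the parity of $n$.
\end{thm}

By Markov's inequality, for any sequence of nonnegative functions $\Xi$ of $(G,\sigma,\omega)$,
\begin{equation}\label{eq-transfer}
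\bE\,\Xi\le(\log n)^2\,\E^*\Xi\qquad\text{with high probability.}
\end{equation}

\section{Proofs of main Theorems}

\subsection{The upper bound in Theorem \ref{thm-reg}}

We need three properties of $G_{n,d}$, which are proved in Sections \ref{sec-mom} and \ref{sec-paths}. The first says that the magnetization is the only slow variable.

\begin{prop}\label{prop-slice}
With high probability, $\Ent(f\mid M)\le C\D(f)$ for every density $f$.
\end{prop}

The second describes the law of the magnetization.

\begin{prop}\label{prop-law}
There is an even, continuous, convex function $I$ on $[-1,1]$ with $I(0)=0$, with $I'(x)\ge cx^3$ on $[0,1)$ and with $I'(x)\le Cx^3$ on $[0,1/2]$, such that for each fixed $\delta>0$, with high probability:
\begin{enumerate}
\item $\pi(m)\asymp n^{-3/4}e^{-nI(m/n)}$ for all $|m|\le n/\log n$;
\item $\pi(m)\ge\exp(-nI(m/n)-n^{2/3})$ for all $|m|\le(1-\delta)n$;
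\item $\pi(m)\le n^Ce^{-nI(m/n)}$ for all $m$.
\end{enumerate}
\end{prop}

The third provides clusters that can move the magnetization. Given constants $b,c_1\in(0,1)$, put $a_\eps=\lfloor b\eps^{-2}\rfloor$. Let $\Gamma_0$ be the event that $\omega$ has at least $c_1n$ isolated vertices. Let $\Gamma_\eps$ be the event that, in addition, at least $c_1n\eps^3$ clusters have size in $[a_\eps,2a_\eps]$. We call these clusters \emph{medium}.

\begin{prop}\label{prop-medium}
There are $b,c_1,\eps_0>0$ such that the following holds with high probability. For every $\sigma$ we have $\bP(\Gamma_0^c\mid\sigma)\le e^{-cn}$. For every $\eps=2^jn^{-1/4}\le\eps_0$ with integer $j\ge0$, and every $|m|\le\eps n$,
\[
\bP(\Gamma_\eps^c\mid M=m)\le e^{-cn\eps^3}.
\]
\end{prop}

For the rest of this subsection, fix a graph with these three properties. For a density $f$, write
\[
\D=\D(f),\qquad\Lambda=1+n^{1/4}\D.
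\]
The upper bound will follow from the next statement.

\begin{prop}\label{prop-main}
Every density $f$ satisfies
\[
\Ent f\le C\Lambda^{8/9}+C\D\log^2n.
\]
Moreover, there is $\eta_0>0$ such that $\D\le\eta_0n^{-1/4}$ implies $\|f\mu-\mu\|_{\mathrm{TV}}\le1/4$.
\end{prop}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm-reg}]
Let $f_t$ be the density at time $t$ from an arbitrary start, and let $H_t=\Ent f_t$. Then $H_t\le H_0\le Cn$ and $H_{t+1}\le H_t-\D(f_t)$. If $H_t$ exceeds a large constant $C_1$, Proposition \ref{prop-main} gives
\[
\D(f_t)\ge c\min\big(n^{-1/4}H_t^{9/8},\,H_t/\log^2n\big)=cn^{-1/4}H_t^{9/8}.
\]
So $H_t^{-1/8}$ increases by at least $cn^{-1/4}$ in each such step, and $H_t\le C_1$ after $Cn^{1/4}$ steps. From then on, the numbers $\D(f_t)$ add up to at most $C_1$. Within a further $\lceil C_1n^{1/4}/\eta_0\rceil$ steps, one of them is at most $\eta_0n^{-1/4}$. Hence $\tmix\le Cn^{1/4}$, and \eqref{eq-gap} gives the bound on $\trel$.
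\end{proof}

We prove Proposition \ref{prop-main} one dyadic scale $R=2^j$ of $Y$ at a time, with $\eps=Rn^{-1/4}$. At each scale we choose an event $\Gamma$ and a family $\cA$ of clusters, both determined by $\omega$, with $\cA$ empty outside $\Gamma$. We then put
\[
\xi=\sum_{\cC\in\cA}\sigma_\cC|\cC|,\qquad M_0=M-\xi,
\]
and let $\cG$ be generated by $\omega$ and the signs of the clusters outside $\cA$. Thus $M_0$ is $\cG$-measurable and, given $\cG$, $\xi$ is a weighted sum of independent uniform signs. The first lemma treats the scales on which $M$ moves diffusively.

\begin{lem}\label{lem-diff}
Let $1\le R=2^j\le n^{1/18}$.
\begin{enumerate}
\item $\nu(R/4<Y\le R/2)\le C\Lambda R^{-9/2}$.
\item Call $m$ exceptional if $\nu(M=m)>C_2\Lambda R^3n^{-3/4}$, where $C_2$ is a suitable constant. The exceptional $m$ with $R/4<|m|n^{-3/4}\le R/2$ have total $\nu$-mass at most $C\D$. For $R=1$, the same holds on the whole range $|m|n^{-3/4}\le1/2$.
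\item There is a number $\bar g\ge0$ with $\bE[(\sqrt f-\bar g)^2;\,Y\le R/2]\le C_Rn^{1/4}\D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell$ be the even integer nearest to $n^{5/8}R^{-3/4}$, and put $L=\eps n/\ell$ and $\gamma=\ell\eps^3$. Then
\[
\ell\ge cn^{7/12},\qquad L\asymp n^{1/8}R^{7/4},\qquad\gamma^2\asymp n^{-1/4}R^{9/2}\le1,\qquad\gamma L=R^4.
\]
Take $\Gamma=\Gamma_\eps$, and let $\cA$ consist of $\lfloor c_1n\eps^3R^{-1/2}\rfloor$ medium clusters and $\lfloor c_1n\rfloor$ isolated vertices. The squared sizes of these medium clusters add up to a number of order $\ell^2$, and each size is at most $2\sqrt n$.

\emph{Step 1: the law of $\xi$.} On $\Gamma$, for all $s>0$, each fixed $K$, and all $|y|\le K\ell$ with the parity of $\xi$,
\begin{equation}\label{eq-xi}
\bP(|\xi|\ge s\ell\mid\cG)\le2e^{-cs^2},\qquad\bP(\xi=y\mid\cG)\ge c_K/\ell.
\end{equation}
The first bound is Hoeffding's inequality. For the second, the Berry--Esseen error for the contribution of the medium clusters is $O(\sqrt n/\ell)$. So this contribution lies within $C_K\sqrt n$ of $y$ with probability at least $\sqrt n/\ell$. The isolated vertices then make up the difference exactly with probability at least $c_K/\sqrt n$.

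\emph{Step 2: jumps of the magnetization.} Let $M'$ be the magnetization after the signs in $\cA$ are resampled. We claim that
\begin{equation}\label{eq-kernel}
\bP(M=m,\,M'=m')\ge c\,\pi(m)/\ell\qquad\text{if }|m|\le\tfrac34\eps n\text{ and }|m-m'|\le2\ell.
\end{equation}
Since $I'\le C\eps^3\le C/\ell$ on $[0,\eps]$, Proposition \ref{prop-law} gives $\pi(k)\asymp\pi(m)$ for $|k-m|\le2\ell$, and $\pi(k)\le C\pi(m)e^{C|k-m|/\ell}$ for all $k$. By \eqref{eq-xi}, $|\xi|\le C\ell$ with conditional probability at least $1/2$. So for $s\ge1$,
\[
\bP(\Gamma,\,|M_0-m|\le s\ell)\le2\mu\big(|M-m|\le(s+C)\ell\big)\le C\ell\pi(m)e^{Cs}.
\]
Using the tail bound in \eqref{eq-xi} again, for an integer $K\ge2$,
\[
\bP\big(\Gamma,\,|M-m|\le\ell,\,|M_0-m|>K\ell\big)\le C\ell\pi(m)\sum_{s\ge K}e^{Cs-c(s-1)^2}.
\]
On the other hand, $\bP(\Gamma,\,|M-m|\le\ell)\ge c\ell\pi(m)$ by Proposition \ref{prop-medium}. For a large constant $K$ we conclude that $\bP(\Gamma,\,|M_0-m|\le K\ell)\ge c\ell\pi(m)$. On this event, $M$ and $M'$ are independent given $\cG$, and \eqref{eq-xi} yields \eqref{eq-kernel}.

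\emph{Step 3: coarse graining.} Let $g(M)=\sqrt{\bE(f\mid M)}$. By \eqref{eq-hell} and Proposition \ref{prop-slice}, both $g(M)$ and $\sqrt{\bE(f\mid\omega)}$ are within $C\sqrt\D$ of $\sqrt f$ in $L^2$. As $(M,\omega)$ and $(M',\omega)$ have the same law,
\begin{equation}\label{eq-dir}
\bE\big(g(M)-g(M')\big)^2\le C\D.
\end{equation}
Consider the cells $Q_j=(j\ell,(j+1)\ell]$ that meet $[-\eps n/2,\eps n/2]$. Let $\pi_j=\pi(Q_j)$, and let $g_j$ be the $\pi$-average of $g$ on $Q_j$. If $m\in Q_j$ and $m'\in Q_j\cup Q_{j+1}$, the right side of \eqref{eq-kernel} is at least $c\,\pi(m)\pi(m')/\pi_j$. Put $\Delta_j=\sqrt{\pi_j}\,|g_{j+1}-g_j|$. Then \eqref{eq-dir} and Jensen's inequality give
\begin{equation}\label{eq-cells}
\sum_j\sum_{m\in Q_j}\pi(m)(g(m)-g_j)^2+\sum_j\Delta_j^2\le C\D.
\end{equation}

\emph{Step 4: conclusion.} All cells have $\pi_j\ge c_R/L$. By Cauchy--Schwarz, $(g_i-g_j)^2\le C_RL^2\D\le C_Rn^{1/4}\D$ for all $i,j$. Together with \eqref{eq-cells} and $\bE(\sqrt f-g(M))^2\le C\D$, this proves part 3.

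For the other parts we treat positive $m$; negative $m$ are handled in the same way. Put $u_j=\sqrt{\pi_j}\,g_j$, so that
\[
\nu(M\in Q_j)=u_j^2+\sum_{m\in Q_j}\pi(m)(g(m)-g_j)^2.
\]
Since $\sum_ju_j^2\le1$, some cell $Q_i\subset[\eps n/16,\eps n/8]$ has $u_i^2\le C/L$. For $i\le k\le j$, Proposition \ref{prop-law} gives $\pi_j/\pi_k\le Ce^{-c\gamma(j-k)}$. Writing $g_j-g_i$ as a telescoping sum, we obtain
\begin{equation}\label{eq-hardy}
u_j\le Ce^{-c\gamma(j-i)}L^{-1/2}+C\sum_{i\le k<j}e^{-c\gamma(j-k)}\Delta_k.
\end{equation}
The cells that meet $(\eps n/4,\eps n/2]$ have $j-i\ge L/10$. By Young's convolution inequality, the sum of $u_j^2$ over these cells is at most $Ce^{-cR^4}+C\gamma^{-2}\D$. With \eqref{eq-cells}, this proves part 1.

Applying Cauchy--Schwarz to \eqref{eq-hardy} instead gives $u_j^2\le C(1+L^2\D)/L$. Hence for $m\in Q_j$,
\[
\pi(m)g_j^2\le Cu_j^2/\ell\le C\Lambda R^3n^{-3/4}.
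\]
When $R=1$ this holds in every cell, because $g_i\le C$ and $(g_i-g_j)^2\le Cn^{1/4}\D$. Now $\nu(M=m)=\pi(m)g(m)^2$. If $C_2$ is large, an exceptional $m$ has $g(m)\ge2g_j$, and so $\nu(M=m)\le4\pi(m)(g(m)-g_j)^2$. Part 2 follows from \eqref{eq-cells}.
\end{proof}

On larger scales, the drift of $|M|$ exceeds its fluctuations. We derive this from reversibility, without estimating the largest cluster.

\begin{lem}\label{lem-ball}
Part 1 of Lemma \ref{lem-diff} also holds for $R=2^j\in(n^{1/18},\eps_0n^{1/4}]$. Moreover, $\nu(|M|>\eps_0n/4)\le C\D/n+e^{-cn}$.
\end{lem}

\begin{proof}
Take $\Gamma=\Gamma_\eps$, and let $\cA$ consist of $k=\lfloor c_1n\eps^3\rfloor$ medium clusters. Put $r=\eta n\eps^2$, with a small constant $\eta$ to be chosen, and $T=n\eps^5=n^{-1/4}R^5\ge n^{1/36}$. Then $r^2/(ka_\eps^2)\asymp\eta^2T$. We have
\begin{equation}\label{eq-ld}
\bP(|\xi|>r\mid\omega)\le2e^{-c\eta^2T},\qquad\bP(\xi\ge3r\mid\cG)\ge e^{-C\eta^2T}\ \text{ on }\Gamma.
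\end{equation}
The first bound is Hoeffding's inequality. For the second, split $\xi$ into $a_\eps\sum_{\cA}\sigma_\cC$ and $\sum_{\cA}(|\cC|-a_\eps)\sigma_\cC$. Both sums are increasing in the signs, and the second is symmetric. By Harris' inequality, the probability is at least half that of the binomial event $\{\sum_{\cA}\sigma_\cC\ge3r/a_\eps\}$, and $3r/a_\eps\le k/2$ for small $\eta$.

Let $\eps n/4<m\le\eps n/2$. By \eqref{eq-ld},
\[
\bP(\Gamma,\,M=m,\,|\xi|\le r)\le\bP(\Gamma,\,M_0\ge m-r)\le e^{C\eta^2T}\mu(M\ge m+2r).
\]
By convexity, $nI((m+2r)/n)-nI(m/n)\ge cr\eps^3=c\eta T$. The errors in Proposition \ref{prop-law} are $o(T)$ in the exponent, because its part 2 is needed only when $\eps\ge1/\log n$. Hence $\mu(M\ge m+2r)\le\pi(m)e^{-c\eta T}$. Fix $\eta$ small enough. With Proposition \ref{prop-medium}, we get
\[
\bP(|\xi|\le r\mid M=m)\le e^{-cT},
\]
and the same bound holds for $-m$. Apply \eqref{eq-event} to $\{|\xi|>r\}$ with $U=\omega$, and to $\{|\xi|\le r,\ R/4<Y\le R/2\}$ with $U=M$. Using Proposition \ref{prop-slice},
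\[
\nu(R/4<Y\le R/2)\le C\D/T+e^{-cT}\le C\Lambda R^{-9/2}.
\]

For the last statement, repeat the argument with $\Gamma=\Gamma_0$, with $\cA$ a set of $\lfloor c_1n\rfloor$ isolated vertices, and with $r=\eta n$ and $T=n$. The bound $\mu(M\ge m+2r)\le\pi(m)e^{-c\eta n}$ holds for all $m>\eps_0n/4$. Indeed, the left side vanishes if $m>(1-2\eta)n$, and otherwise we use Proposition \ref{prop-law} with $\delta=2\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-main}]
Summing Lemmas \ref{lem-diff} and \ref{lem-ball} over the scales gives
\begin{equation}\label{eq-tail}
\nu(Y>y)\le C\Lambda y^{-9/2}\quad\text{for all }y>0,\qquad\text{and hence}\qquad E_\nu Y^4\le C\Lambda^{8/9}.
\end{equation}
For every $m$ we have $\pi(m)\ge cn^{-3/4}\exp(-Cm^4/n^3)$. This follows from Proposition \ref{prop-law} for $|m|\le n/2$, and from $\min\mu\ge e^{-Cn}$ otherwise. Writing $\nu_m=\nu(M=m)$, we obtain from \eqref{eq-chain} and Proposition \ref{prop-slice} that
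\[
\Ent f=\Ent(f\mid M)+\sum_m\nu_m\log\frac{\nu_m}{\pi(m)}\le C\D+C+CE_\nu Y^4+\sum_m\nu_m\log(n^{3/4}\nu_m).
\]
We split the last sum into three parts, in each of which the logarithm is at most $\log n$.
\begin{itemize}
\item If $|m|n^{-3/4}>n^{1/18}/4$, then $\log n\le|m|n^{-3/4}$. These terms contribute at most $E_\nu Y$.
\item The exceptional $m$ of the $O(\log n)$ scales in Lemma \ref{lem-diff} contribute at most $C\D\log^2n$.
\item The remaining $m$ contribute at most $C+\log\Lambda+3E_\nu\log(1+Y)$.
\end{itemize}
With \eqref{eq-tail}, this proves the first statement.

Now suppose that $\D\le\eta_0n^{-1/4}$ with $\eta_0\le1$. Let $R$ be a large constant power of two and $A=\{Y\le R/2\}$. Applying \eqref{eq-tail} to $f$ and to the constant density shows that $\nu(A^c)$ and $\mu(A^c)$ are at most $CR^{-9/2}$. By part 3 of Lemma \ref{lem-diff}, $\|(\sqrt f-\bar g)\mathbf 1_A\|_2\le\sqrt{C_R\eta_0}$. In particular, $|\bar g\sqrt{\mu(A)}-\sqrt{\nu(A)}|\le\sqrt{C_R\eta_0}$. Taking first $R$ large and then $\eta_0$ small, we get
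\[
\|f\mu-\mu\|_{\mathrm{TV}}\le\|\sqrt f-1\|_2\le\sqrt{C_R\eta_0}+|\bar g-1|+\sqrt{\nu(A^c)}+\sqrt{\mu(A^c)}\le\tfrac14.\qedhere
\]
\end{proof}

\subsection{The lower bounds in Theorems \ref{thm-reg} and \ref{thm-ER}}

Here we treat the two models together. Let $S_-$ be the sum of $|\cC|^2$ over the clusters with sign $-1$, and let $A_+=\{\frac12n^{3/4}<M<2n^{3/4}\}$. The following is proved in Section \ref{sec-paths}.

\begin{prop}\label{prop-minus}
In both models, for a suitable constant $C_0$:
\begin{enumerate}
\item $\PR^*(M\ge0\text{ and some minus cluster has size at least }n^{7/10})\le e^{-n^c}$;
\item $\E^*[S_-;\,M\ge0]\le Cn^{7/5}$;
\item $\E^*[(S_--C_0n^{5/4})_+;\,A_+]\le Cn^{9/8}$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of the lower bounds]
We use the test function $F=\min((Y-1)_+,1)$ in \eqref{eq-gap}. Its variance is at least $\mu(Y\le1)\mu(Y\ge2)$. By Theorem \ref{thm-PS}, this is at least $c$ with high probability in the regular case, and at least $c_\delta$ with probability $1-\delta/2$ in the Erd\H{o}s--R\'enyi case. It therefore suffices to prove that, with high probability,
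\begin{equation}\label{eq-form}
\bE\Var(F\mid\omega)\le Cn^{-1/4}.
\end{equation}

Let $\mathcal B$ be the event that at least two clusters have size $n^{3/4}/4$ or more. Given $\omega\in\mathcal B$, two such clusters have opposite signs with probability $1/2$. By spin-flip symmetry, $\bP(\mathcal B)$ is at most four times the $\bP$-probability of the event in part 1 of Proposition \ref{prop-minus}. So \eqref{eq-transfer} gives $\bP(\mathcal B)\le1/n$ with high probability.

Let $\cC_1$ be a largest cluster, and let $\sigma^\cC$ be $\sigma$ with the cluster $\cC$ flipped. Given $\omega$, $F$ is a function of the independent signs $\sigma_\cC\sigma_{\cC_1}$, $\cC\ne\cC_1$. The Efron--Stein inequality gives
\[
\Var(F\mid\omega)\le\frac12\sum_{\cC\ne\cC_1}\bE\big[(F(\sigma^\cC)-F(\sigma))_+^2\,\big|\,\omega\big].
\]
Outside $\mathcal B$, each of these flips changes $M$ by less than $n^{3/4}/2$. It can increase $F$ only if $\frac12<Y<2$ and $\sigma_\cC$ is opposite to the sign of $M$, and the increase is then at most $2|\cC|n^{-3/4}$. Therefore
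\[
\bE\Var(F\mid\omega)\le\bP(\mathcal B)+4n^{-3/2}\,\bE[S_-;\,A_+].
\]
By part 3 of Proposition \ref{prop-minus} and \eqref{eq-transfer}, with high probability the last expectation is at most $C_0n^{5/4}+Cn^{9/8}\log^2n$. This proves \eqref{eq-form}.
\end{proof}

\subsection{Proof of Corollary \ref{cor-FK}}

Let $S'=\sum_{\cC\ne\cC_1}|\cC|^2$. Given $\omega$ and a cluster $\cC\ne\cC_1$, with probability at least $1/8$ we have $\sigma_\cC=-1$, $\sigma_{\cC_1}=1$, and a nonnegative total spin on the other clusters. In that case $M\ge0$. Hence $\bE S'\le8\,\bE[S_-;\,M\ge0]$, which is at most $Cn^{7/5}\log^2n=o(n^{3/2})$ with high probability, by Proposition \ref{prop-minus} and \eqref{eq-transfer}. This bounds all clusters other than $\cC_1$. Also,
\[
\bE\big(|M|-|\cC_1|\big)^2\le\bE\big(M-\sigma_{\cC_1}|\cC_1|\big)^2=\bE S',
\]
so the limit law follows from Theorem \ref{thm-PS}.\qed

\section{Moment calculations}\label{sec-mom}

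This section concerns the regular case and proves Proposition \ref{prop-law}. We follow the setup of \cite[Sections 2.2 and 4.1]{PS}. The new points are that $m$ may be of order $n$, that the two copies may have different magnetizations, and that we keep track of the error term.

Consider one copy of the model, with spins in $\{\pm1\}$, or two copies, with spins in $\{\pm1\}^2$. Let $\psi$ be the edge weight. Let $h$ be a symmetric law on pairs of spins, with marginal $\bar h$, and let $Z_h$ be the contribution of the configurations with empirical edge law $h$. With $\mathsf H$ the Shannon entropy, put
\[
\Phi(h)=\frac d2\mathsf H(h)-(d-1)\mathsf H(\bar h)+\frac d2\langle h,\log\psi\rangle.
\]
The mean $\E Z_h$ is an explicit ratio of factorials \cite[Section 2.2]{PS}. By Stirling's formula, $\E Z_h\le n^Ce^{n\Phi(h)}$ for all $h$. Uniformly over feasible $h$ bounded away from the boundary of the simplex,
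\begin{equation}\label{eq-stirling}
\E Z_h=n^{-k/2}A(h)e^{n\Phi(h)}\big(1+O(1/n)\big).
\end{equation}
Here $A$ is smooth and positive, and $k$ is the dimension of the simplex, which is $2$ for one copy and $9$ for two.

\subsection{The maximizers}

Add constant external fields to the model, so that $\Phi$ gains a term linear in $\bar h$. A maximizer of the resulting function has full support and corresponds to a fixed point of belief propagation \cite{DMS}. It is therefore the edge marginal of a Gibbs measure on the $d$-regular tree. Since $(d-1)\theta=1$, the Ising model on this tree has a unique Gibbs measure in every constant field. The same is true for two copies with possibly different fields, because the copies are independent given any boundary condition.

For one copy in the field $B$, the maximizer is thus proportional to $\exp(\beta ab+z(a+b))$ for $a,b=\pm1$. The parameter $z$ and the mean spin $x$ satisfy
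\[
B=z-(d-1)\atanh(\theta\tanh z),\qquad x=\tanh\big(z+\atanh(\theta\tanh z)\big).
\]
The map $z\mapsto x$ is an analytic diffeomorphism from $\R$ onto $(-1,1)$. We use $x$ as the parameter, and write $h_x$, $z(x)$ and $B(x)$. Note that
\[
\frac{dB}{dz}=\frac{(1-\theta^2)\tanh^2z}{1-\theta^2\tanh^2z}.
\]
Let $\varphi(x)$ be the maximum of $\Phi$ over the laws with mean spin $x$, and put $I(x)=\varphi(0)-\varphi(x)$. Since $y\mapsto\varphi(y)+B(x)y$ is maximal at $y=x$, we have $I'=B$. This gives the properties of $I$ listed in Proposition \ref{prop-law}.

For one copy with fixed mean spin, $\bar h$ is fixed, so $\Phi$ is strongly concave with maximizer $h_x$. For two copies with fixed mean spins $x$ and $x'$, the unique maximizer is $h_x\otimes h_{x'}$, with value $\varphi(x)+\varphi(x')$.

We check that this second maximum is nondegenerate. Let $(U,V)$ have law $h_x\otimes h_{x'}$. Perturb this law by the factor $1+su(U,V)$, where $u$ is symmetric and centered, and put $\bar u(U)=E(u\mid U)$. The second derivative of $\Phi$ at $s=0$ is $-\frac d2Eu^2+(d-1)E\bar u^2$. If the perturbation preserves both mean spins, then $\bar u$ is a multiple of the product of the two centered spins. Under $h_x$, the two endpoints have correlation $\frac12(\tanh(z+\beta)-\tanh(z-\beta))\le\theta$. So $E[\bar u(U)\bar u(V)]\le\theta^2E\bar u^2$, and
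\[
2E\bar u^2=E\big[u\cdot(\bar u(U)+\bar u(V))\big]\le\big(2(1+\theta^2)\,Eu^2\,E\bar u^2\big)^{1/2}.
\]
Thus $E\bar u^2\le\frac12(1+\theta^2)Eu^2$. As $(d-1)(1+\theta^2)=d-1+\theta$, the second derivative is at most $-\frac12(1-\theta)Eu^2$.

\subsection{First and second moments}

\begin{lem}\label{lem-mom}
Fix $\delta>0$. Uniformly over $x=m/n$ and $x'=m'/n$ in $[-1+\delta,1-\delta]$,
\[
\E Z_m=n^{-1/2}e^{n\varphi(x)}\big(A_1(x)+O_\delta(1/n)\big),\qquad\E[W_mW_{m'}]=A_2(x,x')+O_\delta(1/n),
\]
where $A_1$ and $A_2$ are smooth and positive. Also, $\E Z_m\le n^Ce^{n\varphi(m/n)}$ for all $m$.
\end{lem}

\begin{proof}
The last bound holds because there are polynomially many $h$. For the other two, sum \eqref{eq-stirling} over the feasible $h$ with the given magnetizations. These $h$ form a translate of $n^{-1}$ times a fixed lattice, of dimension $1$ for one copy and $7$ for two. The maximizer is unique, interior and nondegenerate, and it depends smoothly on $(x,x')$. So the terms at distance more than $n^{-2/5}$ from it are negligible.

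In the remaining terms, expand $A$ to first order and $\Phi$ to third order. This gives a Gaussian weight times $1+n^{-1/2}\mathcal P$, where $\mathcal P$ is an odd polynomial in the displacement multiplied by $\sqrt n$, and the remainder has relative total contribution $O(1/n)$. By Poisson summation, the lattice sum of a Gaussian times a polynomial equals the corresponding integral up to an exponentially small error, uniformly in the translate. The odd term integrates to zero. We obtain the formula for $\E Z_m$, and also
\[
\E[Z_mZ_{m'}]=n^{-1}e^{n\varphi(x)+n\varphi(x')}\big(\tilde A(x,x')+O_\delta(1/n)\big)
\]
with $\tilde A$ smooth and positive. Dividing proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-law}]
Since $A_2$ is smooth and symmetric, Lemma \ref{lem-mom} gives
\[
\E(W_m-W_{m'})^2\le C\big((x-x')^2+1/n\big)\qquad\text{for }|x|,|x'|\le1/2.
\]
In the range $|m|\le n/\log n$, take a grid through $m_0$ with even spacing of order $\sqrt n$. The expected sum of $|W_m-W_{m'}|$ over consecutive grid points is $O(1/\log n)$. So is the expected sum, over all $m$ in the range, of $(W_m-W_{m^*})^2$, where $m^*$ is the grid point nearest to $m$. By Theorem \ref{thm-PS},
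\begin{equation}\label{eq-W1}
\max_{|m|\le n/\log n}|W_m/W_{m_0}-1|\to0\qquad\text{in probability.}
\end{equation}

For $|m|\le(1-\delta)n$, the Paley--Zygmund inequality gives $\PR(W_m\ge1/2)\ge c_\delta$. A switching of two edges changes $\log Z_m$ by at most a constant. Hence $\log Z_m$ deviates from its mean by $s$ with probability at most $2e^{-cs^2/n}$ \cite[Theorem 2.19]{Wormald}. Combining these facts with Markov's inequality, with high probability
\begin{equation}\label{eq-W2}
W_m\ge\exp(-n^{3/5})\ \text{ for all }|m|\le(1-\delta)n,\qquad W_m\le n^2\ \text{ for all }m.
\end{equation}
The terms with $|m|>n/\log n$ are therefore negligible in $Z=\sum_mZ_m$, and \eqref{eq-W1} gives $Z\asymp W_{m_0}n^{1/4}e^{n\varphi(0)}$. Dividing $Z_m=W_m\E Z_m$ by $Z$ proves all three statements.
\end{proof}

\section{Cluster and path counts}\label{sec-paths}

\subsection{The minus side under the planted measure}

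Condition on $\sigma$ under $\PR^*$. Write $M=m=xn$, and let $N=(n-m)/2$ be the number of minus vertices.

In the Erd\H{o}s--R\'enyi case, the pairs $uv$ are edges independently, with probabilities $\frac dn(1+\theta\sigma_u\sigma_v)/(1+\sigma_u\sigma_v/n)$. Multiplying by $p$, we see that the open graph on the minus vertices is exactly $G(N,2/(n+1))$.

In the regular case, the planted measure is invariant under permutations of the $dN$ minus half-edges. Let $\hat q$ be the fraction of these half-edges that are open. Given $\hat q$, the open minus edges form a uniformly random partial matching of the corresponding size. By Lemma \ref{lem-mom} and strong concavity, the empirical edge law is concentrated at $h_x$, with Gaussian tails. Given the edge law, the number of open minus edges is binomial. So for $|x|\le1/2$ and $s>0$,
\begin{equation}\label{eq-q}
\PR^*\big(|\hat q-q(x)|>s\mid M=m\big)\le n^Ce^{-cns^2},\qquad q(x)=\frac{p\,h_x(-1,-1)}{\bar h_x(-1)}=\frac p{1+e^{2z(x)-2\beta}}.
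\end{equation}
Here $p=2/d$ and $e^{2\beta}=d/(d-2)$. Thus $q(0)=\theta$, and $q'$ is negative and bounded away from $0$ and $-\infty$ on $[-1/2,1/2]$.

\begin{proof}[Proof of Proposition \ref{prop-minus}]
In the regular case, $\PR^*(M>n/2)\le e^{-cn}$ by Lemma \ref{lem-mom}, so we may assume $0\le x\le1/2$. A uniform partial matching is a uniform subset of a uniform maximal matching. By \eqref{eq-q}, outside an event of probability $\exp(-cn^{1/3})$, the open minus graph is contained in Bernoulli percolation with parameter $q(x)+2n^{-1/3}$ on a multigraph of maximum degree $d$. We condition on this multigraph.

In both models it therefore suffices to bound a Bernoulli percolation in which the expected number of open paths of length $k$ from any vertex is at most $C\rho^k$, where
\[
\rho=1-cx+Cn^{-1/3}.
\]
Its clusters are dominated by those of a branching process with binomial offspring of mean at most $1+Cn^{-1/3}$. The standard tail bound for the total progeny gives
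\begin{equation}\label{eq-GW}
P(|\cC(v)|\ge k)\le C(k^{-1/2}+n^{-1/3}).
\end{equation}
By Markov's inequality, the largest cluster has size at least $Cn^{2/3}$ with probability at most $1/e$. Hutchcroft \cite[Theorem 2.2]{Hutchcroft} proved that, for percolation on any weighted graph, if the largest cluster has size at least $k$ with probability at most $1/e$, then it has size at least $\alpha k$ with probability at most $e^{-\alpha/9}$, for every $\alpha\ge1$. This proves part 1. Summing \eqref{eq-GW} up to $k=n^{7/10}$ gives $E|\cC(v)|\le Cn^{2/5}$, which proves part 2.

On $A_+$ we have $\rho\le1-cn^{-1/4}$. Counting paths,
\[
\chi:=\max_vE|\cC(v)|\le C\sum_{k\ge0}\rho^k\le Cn^{1/4}.
\]
The sum $S$ of the squared cluster sizes is increasing in the set of open edges, and $ES\le n\chi$. The BK inequality bounds the contribution to $ES^2$ of pairs of distinct clusters by $(ES)^2$. The tree-graph inequality of \cite{AN} gives $E|\cC(v)|^3\le3\chi^5$. Hence $\Var S\le E\sum_\cC|\cC|^4\le3n\chi^5\le Cn^{9/4}$, and part 3 follows.
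\end{proof}

\subsection{Medium clusters}

We use an exploration process of the kind studied in \cite{NP}, cut into blocks to obtain an exponential bound.

\begin{proof}[Proof of Proposition \ref{prop-medium}]
Fix a set of at least $n/(d+1)$ pairwise non-adjacent vertices. Given $\sigma$, they are isolated in $\omega$ independently, each with probability at least $(1-p)^d$. This gives the bound for $\Gamma_0$ when $c_1$ is small.

For the medium clusters, we first work under $\PR^*(\cdot\mid M=m)$, with $|m|\le\eps n$. By \eqref{eq-q}, we have $\hat q=\theta+O(\eps)$ outside an event of probability $n^Ce^{-cn\eps^2}$. Condition on $\sigma$ and on such a value of $\hat q$. Write $a=a_\eps$, and let $K$ be a large constant.

We explore the minus clusters one after another. Each exploration starts at an untouched vertex, whose $d$ half-edges become active. In one step we examine an active half-edge and reveal whether it is open. If it is, we reveal its partner, and the unexamined half-edges at the partner's vertex become active. The step is a \emph{collision} if that vertex was already touched. During the first $\eps n$ steps, the examined half-edge is open with conditional probability $\theta+O(\eps)$.

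Group the steps into $\lceil n\eps^3\rceil$ blocks. A block ends at its first collision, or when more than $K\sqrt a$ half-edges are active, or after $Ka$ steps. Its active half-edges are then abandoned. The block is \emph{successful} if it completes a cluster of size in $[a,2a]$. If $b\le1/(2K)$, there are at most $\eps n$ steps in total.

Consider first an ideal block, with no collisions, in which half-edges are open independently with probability $\theta$. Its clusters are independent critical branching processes, which have size $j$ with probability of order $j^{-3/2}$. With probability at least $4c_2$, for some $c_2>0$, one of the first $\lceil\sqrt a\rceil$ of them has size in $[a,2a]$. They take more than $Ka$ steps in total with probability $O(K^{-1/2})$. By Kolmogorov's maximal inequality, the number of active half-edges exceeds $K\sqrt a$ within $Ka$ steps with probability $O(1/K)$. Fix $K$ so that an ideal block succeeds with probability at least $3c_2$ whenever $a$ is large.

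Now consider a real block, conditionally on the past. Its sequence of open and closed outcomes has relative entropy at most $CKa\eps^2\le CKb$ with respect to the ideal sequence. At any time, touched vertices carry at most $Cn\eps^3K\sqrt a$ unexamined half-edges. So the block has a collision with probability at most
\[
Ka\cdot C\eps^3K\sqrt a\le CK^2b^{3/2}.
\]
Fix $b$ small, and then $\eps_0$ small enough that $a$ is large. By Pinsker's inequality, each block succeeds with conditional probability at least $2c_2$. The Chernoff bound now gives, for $c_1\le c_2$,
\[
\PR^*(\Gamma_\eps^c\mid M=m)\le e^{-cn\eps^3}.
\]

The left side equals $\E[W_m\bP(\Gamma_\eps^c\mid M=m)]$. By Markov's inequality, with high probability $\bP(\Gamma_\eps^c\mid M=m)\le n^2e^{-cn\eps^3}/W_m$ for all the pairs $(\eps,m)$ in the statement. If $|m|\le n/\log n$, then $W_m\ge1/n$ by \eqref{eq-W1}, while $n\eps^3\ge n^{1/4}$. Otherwise $W_m\ge\exp(-n^{3/5})$ by \eqref{eq-W2}, while $n\eps^3\ge n/\log^3n$. In both cases the loss is absorbed by decreasing $c$.
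\end{proof}

\subsection{Path counts and the covariance matrix}

From now on, $G$ is a simple $d$-regular graph whose adjacency matrix $\mathsf A$ has second largest eigenvalue at most $2\sqrt{d-1}+0.1<d$. By Friedman's theorem \cite{Friedman}, $G_{n,d}$ has this property with high probability. For $0<s\le\beta$ and $\zeta\in\R^n$, let $\Sigma_{s,\zeta}$ be the covariance matrix of the Ising model on $G$ at inverse temperature $\beta-s$ in the external field $\zeta$.

\begin{lem}\label{lem-cov}
Uniformly in $\zeta$, we have $\|\Sigma_{s,\zeta}\|\le C/s$. If $y\in\R^n$ has coordinate sum zero, then
\[
\|\Sigma_{s,\zeta}\,y\|_2\le Cs^{-1/2}\|y\|_2.
\]
\end{lem}

\begin{proof}
Write $\Sigma=\Sigma_{s,\zeta}$ and $\theta_s=\tanh(\beta-s)$, so that $\rho:=(d-1)\theta_s\le1-cs$. By Weitz's theorem \cite{Weitz}, the marginal at a vertex $u$ equals the root marginal on the tree of self-avoiding walks from $u$. In this tree each vertex inherits its field from $G$, and the leaves that close a cycle have fixed spins. A child with effective field $z$ contributes $\atanh(\theta_s\tanh z)$ to the effective field of its parent, and this function has derivative in $[0,\theta_s]$. Differentiating in $\zeta_v$, as in \cite{CLV}, gives
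\[
\Sigma(u,v)=\Var(\sigma_u)\sum_{\wp:u\to v}w(\wp).
\]
The sum is over non-backtracking walks. The trivial walk has weight $1$, walks that are not self-avoiding have weight $0$, and extending a walk by one edge multiplies its weight by a number in $[0,\theta_s]$. The row sums of $\Sigma$ are therefore at most $1+C\sum_k\rho^k$, which proves the first bound.

Let $(X_k)$ be the non-backtracking random walk from $u$, with directed edges $e_k=(X_{k-1},X_k)$. Put $r_k=(d-1)^kw(X_0,\dots,X_k)$. This process is adapted and non-increasing, and $0\le r_k\le\rho^k$. We have
\[
\frac{(\Sigma y)_u}{\Var(\sigma_u)}=y_u+\frac d{d-1}E_u\sum_{k\ge1}r_ky_{X_k}.
\]
Since $y$ has sum zero, there is a vector $\tilde y$ with $\theta(d\,\mathrm{Id}-\mathsf A)\tilde y=y$ and $\|\tilde y\|_2\le C\|y\|_2$. On directed edges, define $\phi(v,v')=\tilde y_{v'}-\theta\tilde y_v$. Using $\theta=1/(d-1)$, we compute
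\[
E[\phi(e_{k+1})\mid X_0,\dots,X_k]=\theta(\mathsf A\tilde y)_{X_k}-\theta\tilde y_{X_{k-1}}-\theta\tilde y_{X_k}=\phi(e_k)-y_{X_k}.
\]
Summation by parts gives
\[
E_u\sum_{k\ge1}r_ky_{X_k}=E_u\big[r_1\phi(e_1)\big]-E_u\sum_{k\ge1}(r_k-r_{k+1})\phi(e_{k+1}).
\]
The weights $r_k-r_{k+1}$ are nonnegative, have sum at most $1$, and are at most $\rho^k$. By Cauchy--Schwarz,
\[
(\Sigma y)_u^2\le Cy_u^2+C\sum_{k\ge0}\rho^kE_u\phi(e_{k+1})^2.
\]
If $u$ is uniform, then each $e_k$ is a uniform directed edge. So $\sum_uE_u\phi(e_k)^2\le4\|\tilde y\|_2^2$, and summing over $u$ gives $\|\Sigma y\|_2^2\le C\|y\|_2^2/s$.
\end{proof}

\subsection{Entropy given the magnetization}

\begin{proof}[Proof of Proposition \ref{prop-slice}]
The matrix $J=d\,\mathrm{Id}+\mathsf A$ is nonnegative definite, has norm $2d$, and has the constant vector as an eigenvector. Let $\mathsf N$ be a Brownian motion in $\R^n$, independent of $(\sigma,\omega)$, and put
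\[
U_s=sJ^{1/2}\sigma+\mathsf N_s,\qquad0\le s\le\beta.
\]
By Bayes' formula, given $(U_{s'})_{s'\le s}$, the configuration $\sigma$ is an Ising model at inverse temperature $\beta-s$ in the field $J^{1/2}U_s$. For $s'<s$ and $\tau=s-s'$, the conditional density of $U_s$ given $U_{s'}$ is proportional to $\exp(-\|u-U_{s'}\|_2^2/2\tau)$ times the partition function of that model. The Hessian of its negative logarithm is
\begin{equation}\label{eq-hess}
\tau^{-1}\mathrm{Id}-J^{1/2}\,\Sigma_{s,J^{1/2}u}\,J^{1/2}.
\end{equation}
Let $f_s(u)=\bE(f\mid U_s=u)$. Then $\nabla f_s=J^{1/2}\mathrm{Cov}(f,\sigma\mid U_s=u)$. Since Lemma \ref{lem-cov} holds in every field, the conditional law of $\sigma$ is sub-Gaussian with variance parameter $C/s$. The variational formula for entropy then gives the entropic stability estimate of \cite{CE},
\begin{equation}\label{eq-fisher}
\bE\,\frac{\|\nabla f_s(U_s)\|_2^2}{f_s(U_s)}\le\frac Cs\Ent(f\mid U_s).
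\end{equation}
We also use the Bakry--\'Emery theorem. It states that if a density on an affine space has negative logarithm with Hessian at least $1/(2\tau)$, then $\Ent F\le\tau E[\|\nabla F\|_2^2/F]$ for positive $F$.

\emph{Step 1: removing the constant direction.} Take $s'=0$. By the second bound in Lemma \ref{lem-cov}, the restriction of \eqref{eq-hess} to vectors with sum zero is at least $s^{-1}-Cs^{-1/2}$. Fix a constant $s_0>0$ for which this is at least $1/(2s_0)$ at $s=s_0$. Let $V$ be the sum of the coordinates of $U_{s_0}$. Apply the Bakry--\'Emery theorem on each hyperplane where $V$ is constant. With \eqref{eq-chain} and \eqref{eq-fisher},
\[
\Ent(f\mid V)=\Ent(f\mid U_{s_0})+\Ent\big(f_{s_0}(U_{s_0})\mid V\big)\le C\Ent(f\mid U_{s_0}).
\]
The variable $V$ is $s_0\sqrt{2d}\,M$ plus independent noise. Hence $\Ent(f\mid M)=\Ent(f\mid M,V)\le\Ent(f\mid V)$.

\emph{Step 2: reaching a product measure.} If $s'\ge s_0$ and $\tau$ is at most a small constant, the first bound in Lemma \ref{lem-cov} shows that \eqref{eq-hess} is at least $1/(2\tau)$ on all of $\R^n$. The same argument, conditionally on $U_{s'}$, gives $\Ent(f\mid U_{s'})\le C\Ent(f\mid U_s)$. After a bounded number of such steps,
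\[
\Ent(f\mid M)\le C\Ent(f\mid U_\beta).
\]
Given $U_\beta$, the spins are independent. Partition the vertices into independent sets $V_1,\dots,V_{d+1}$. Shearer's inequality and \eqref{eq-chain} give
\[
\Ent(f\mid U_\beta)\le\sum_j\Ent(f\mid U_\beta,\sigma_{V_j^c})\le\sum_j\Ent(f\mid\sigma_{V_j^c}).
\]

\emph{Step 3: isolated vertices.} Generate $\omega$ from independent Bernoulli$(p)$ coins on the edges, an edge being open when its coin is $1$ and its spins agree. Let $\mathcal I$ be the set of vertices of $V_j$ all of whose coins are $0$. It is independent of $\sigma$, and it contains each vertex of $V_j$ with probability $(1-p)^d$. Moreover, $\omega$ is a function of the coins and of $\sigma_{\mathcal I^c}$. Given $\sigma_{V_j^c}$, the spins in $V_j$ are independent. By \eqref{eq-chain} and Shearer's inequality,
\[
\D(f)\ge E_{\mathcal I}\Ent(f\mid\sigma_{\mathcal I^c})\ge(1-p)^d\Ent(f\mid\sigma_{V_j^c}).
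\]
The last three displays prove the proposition.
\end{proof}

\end{document}
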